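\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\begin{document}

\title[Pointwise limits along rational powers]{A pointwise limit formula along rational powers for two-step nilpotent groups}
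\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis showed that multiple ergodic averages of commuting transformations along $[n^{c_1}],\ldots,[n^{c_\ell}]$, where the $c_i$ are distinct positive non-integers, converge in the mean to a product of conditional expectations. For rational exponents we prove that this formula holds almost everywhere, and that the transformations need only generate a two-step nilpotent group. There is no restriction on the number or the size of the exponents. The proof rests on a decay estimate that is uniform over all systems. To obtain it, we cover the integers evenly by values of binary forms along which all the iterates are again integer forms.
\end{abstract}

\subjclass[2020]{Primary: 37A30; Secondary: 37A44, 11B30, 05D10}
\keywords{Multiple ergodic averages, pointwise convergence, fractional powers, nilpotent groups, nilsequences.}

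\maketitle

\section{Introduction}

In \cite{Fr15}, Frantzikinakis proved a multidimensional Szemer\'edi theorem for Hardy sequences of different growth by evaluating the limit of the associated multiple ergodic averages. In the model case of his theorem, $c_1,\ldots,c_\ell$ are distinct positive non-integers, $T_1,\ldots,T_\ell$ are commuting invertible measure preserving transformations of a probability space $(X,\X,\mu)$, and for bounded functions $f_1,\ldots,f_\ell$ one has
\begin{equation}\label{E:formula}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N f_1(T_1^{[n^{c_1}]}x)\cdots f_\ell(T_\ell^{[n^{c_\ell}]}x)=\tilde f_1(x)\cdots\tilde f_\ell(x)
\end{equation}
in $L^2(\mu)$. Here $\tilde f_i$ is the projection of $f_i$ on the $T_i$-invariant functions. He asked whether \eqref{E:formula} holds almost everywhere, already for $\ell=2$ and $T_1=T_2$ \cite[Problem 3]{Fr15}.

The assumptions on the iterates have since been weakened a great deal, by Tsinas \cite{Ts23} for one transformation and by Donoso, Koutsogiannis, Kuca, Sun and Tsinas \cite{DKKST} for commuting ones. These are theorems on mean convergence. Almost everywhere convergence in \eqref{E:formula} for $\ell=1$ is contained in \cite{BKQW}, and there are pointwise theorems for multiple averages built from a single fractional power \cite{Da25,Mo26}. For integer polynomials of distinct degrees and commuting transformations, pointwise convergence was proved by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, following Krause, Mirek and Tao \cite{KMT}.

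Some relation between the transformations is needed, since otherwise even mean convergence can fail \cite{FLW}. The theorems of Leibman \cite{Le98} and Walsh \cite{Wa12} suggest that it is enough for them to generate a nilpotent group. For groups of step two, Koutsogiannis, Kuca and Sun \cite{KKS} recently obtained seminorm estimates and formulas for $L^2$ limits along polynomials of distinct degrees. Pointwise theorems for nilpotent groups have been proved for polynomial averages of \emph{one} function, by Ionescu, Magyar, Mirek and Szarek \cite{IMMS} in step two and by Song \cite{So26} in every step.

In this article we show that if the exponents are rational, then \eqref{E:formula} holds \emph{almost everywhere} whenever $T_1,\ldots,T_\ell$ generate a \emph{two-step nilpotent} group. For example, let $T,S$ be the generators of any measure preserving action of the discrete Heisenberg group, and let $R$ be their commutator. If these three transformations are ergodic, then for bounded $f,g,h$ and almost every $x$,
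$$
\frac1N\sum_{n=1}^N f(T^{[n^{3/2}]}x)\,g(S^{[n^{7/3}]}x)\,h(R^{[n^{23/6}]}x)\to\int f\,d\mu\int g\,d\mu\int h\,d\mu .
$$
This holds although $n^{23/6}=n^{3/2}\cdot n^{7/3}$ is, to leading order, the power of $R$ that appears when the first two iterates are interchanged.

Our theorem strengthens the conclusion of \cite{Fr15} and weakens its hypothesis on the transformations, but it does not cover all the sequences considered there. We do not treat irrational exponents or general Hardy sequences, nor groups of step three or more.

\section{Main results}

\subsection{Our setup}
A \emph{two-step system} $(X,\X,\mu,T_1,\ldots,T_\ell)$ consists of a probability space and invertible measure preserving transformations whose commutators commute with each of $T_1,\ldots,T_\ell$. Commuting transformations are a special case. We write $\cI_T$ for the $\sigma$-algebra of $T$-invariant sets.

\subsection{Results in ergodic theory}
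\subsubsection{The limit formula}

\begin{theorem}\label{T:main}
Let $c_1,\ldots,c_\ell$ be distinct positive rational numbers, none of which is an integer. For every two-step system $(X,\X,\mu,T_1,\ldots,T_\ell)$ and all $f_1,\ldots,f_\ell\in L^\infty(\mu)$ we have
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell f_i(T_i^{[n^{c_i}]}x)=\prod_{i=1}^\ell\E(f_i|\cI_{T_i})(x)
$$
for almost every $x\in X$.
\end{theorem}

We deduce this from the following estimate.

\begin{theorem}\label{T:decay}
For $c_1,\ldots,c_\ell$ as above there are $c,C>0$, depending only on these exponents, with the following property. In any two-step system, let $f_1,\ldots,f_\ell$ be bounded by $1$, and suppose that $f_k=g-T_kg$ for some $k$ and some $g$ bounded by $1$. Then for every $N\in\N$,
$$
\norm{\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^{[n^{c_i}]}f_i}_{L^2(\mu)}\le C\exp(-(\log N)^c).
$$
\end{theorem}

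\subsubsection{Multiple recurrence and equidistribution}

\begin{corollary}
Under the assumptions of Theorem~\ref{T:main}, let $A\in\X$. For almost every $x\in A$, the set of $n$ such that $T_i^{[n^{c_i}]}x\in A$ for $i=1,\ldots,\ell$ has positive natural density. Moreover,
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mu\big(A\cap T_1^{-[n^{c_1}]}A\cap\cdots\cap T_\ell^{-[n^{c_\ell}]}A\big)\ge\mu(A)^{\ell+1}.
$$
\end{corollary}

The first claim holds because $\E({\bf 1}_A|\cI_{T_i})>0$ almost everywhere on $A$. The second follows, as in \cite{Fr15}, from the inequality $\int f\prod_{i=1}^\ell\E(f|\X_i)\,d\mu\ge(\int f\,d\mu)^{\ell+1}$, valid for bounded $f\ge0$ and arbitrary sub-$\sigma$-algebras $\X_i$ \cite[Lemma 1.6]{Chu}. Applying Theorem~\ref{T:main} to a countable dense set of continuous functions gives:

\begin{corollary}
Suppose in addition that $\mu$ is a Borel measure on a compact metric space $X$ and that each $T_i$ is ergodic. Then for almost every $x$ the sequence $(T_1^{[n^{c_1}]}x,\ldots,T_\ell^{[n^{c_\ell}]}x)$ is equidistributed in $X^\ell$ with respect to $\mu^{\otimes\ell}$.
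\end{corollary}

\subsection{Key ingredients and proof plan}
From now on $c_1>\cdots>c_\ell$, and $c_i=p_i/m$ with integers $m$ and $p_i\ge2$.

\subsubsection{Key ingredients}\mbox{}

\medskip\noindent\emph{Binary forms.} If an integer form $\fn(v)$ in two variables is close to the $m$-th power of a real linear form, then $\fn(v)^{c_i}$ is extremely close to a real form of degree $p_i$. We choose $\fn$ at random so that $[\fn(v)^{c_i}]$ is exactly an integer form on a large rectangle, while each value $\fn(v)$, with $v$ primitive, is almost uniformly distributed (Section~\ref{S:forms}). Polynomial patterns in Hardy sequences were used by Frantzikinakis and Wierdl \cite{FW}. What matters here is that our polynomials are homogeneous, so that different iterates have no monomial in common.

\medskip\noindent\emph{Seminorm estimates.} We use PET induction \cite{Be87,Le98}, keeping track of the fastest iterate as in \cite{CFH,Fr15}, and quantitative concatenation \cite{Ku23,KKL}, which goes back to \cite{TZ,PP}. The resulting seminorms involve commutator directions (Section~\ref{S:highest}). We remove these by a variant of the seminorm smoothing of Frantzikinakis and Kuca \cite{FK} (Section~\ref{S:lower}). A qualitative form of the outcome, for polynomials in one variable, is proved in \cite{KKS}.

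\medskip\noindent\emph{Nilsequences.} We use the inverse theorem of Leng, Sah and Sawhney \cite{LSS} and the equidistribution theorem of Leng \cite{Leng}. Their quasi-polynomial bounds make our estimates summable along lacunary sequences.

\subsubsection{Combining the key ingredients}
For averages along forms, the seminorm estimates let us replace all factors but the last by nilsequences that vanish to order greater than $p_\ell$ at the origin. Such nilsequences cannot imitate a phase of degree $p_\ell$; orders of vanishing are exploited in a similar way in \cite[Section 7]{CFH}. With the degree lowering method of Peluse and Prendiville \cite{Pe19,PP}, this shows that the multiple average is controlled by a single average of the last function (Section~\ref{S:corr}). Averaging over the random form, we then replace the functions in the original problem by approximate eigenfunctions, one at a time, until only an exponential sum remains (Section~\ref{S:proof}).

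\subsection{Further directions}
The statement one would like to have is the following.
\begin{problem}
Show that Theorem~\ref{T:main} holds for nilpotent groups of every step and for all the Hardy sequences of different growth allowed in \cite{Fr15}.
\end{problem}
Rationality is essential for Proposition~\ref{P:forms}. The restriction on the step is essential in Sections~\ref{S:highest} and~\ref{S:lower}, where we need the commutator directions to be central.

\subsection{Notational conventions}
We write $Tf=f\circ T$ and $e(t)=e^{2\pi it}$. The distance from $t$ to the nearest integer point is $\|t\|$, and $\cC$ is complex conjugation. In an iterate, $[t]$ is the integer part; as a range, $[K]=\Z\cap[1,K]$. Implicit constants may depend on $m,p_1,\ldots,p_\ell$.

Throughout, $\delta\in(0,1/10)$ is a parameter. A quantity is \emph{moderate} if it is at most $\exp((\log\frac1\delta)^{O(1)})$. We write $t\gtrapprox1$ if $1/|t|$ is moderate, and ``for many'' means ``for a proportion $\gtrapprox1$''. Statements in this language are read as follows. For every choice of the constants implicit in the hypotheses there are constants for which the conclusion holds, provided that the length parameter ($H$, $K$ or $N$) exceeds a suitable moderate quantity. No constant depends on $\delta$, on the length parameter, on the system or on the functions.

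\section{Background material}

\subsection{Box seminorms}
Let an abelian group $Y$ act on the right on a countable set, and let $\int$ denote a multiple of the sum over this set. Put $\Delta_yf(x)=f(x)\overline{f(xy)}$, and write $\Delta_{(y_1,\ldots,y_s)}=\Delta_{y_1}\cdots\Delta_{y_s}$. A \emph{direction} is a finitely supported probability measure $\nu$ on $Y$, and $\nu^\circ$ is the convolution of $\nu$ with its reflection. Define
$$
\nnorm f_{\nu_1,\ldots,\nu_s}^{2^s}=\E_{y_1\sim\nu_1^\circ}\cdots\E_{y_s\sim\nu_s^\circ}\int\Delta_{(y_1,\ldots,y_s)}f .
$$
We always assume that the functions are bounded by $1$, and that their supports have measure $O(1)$ even after multiplication by the supports of $O(1)$ of the directions in use. The following facts are standard; see \cite{KKL}.
\begin{enumerate}
\item[(B1)] The order of the directions is irrelevant, and $\nnorm f_{\nu_1,\ldots,\nu_s}^{2^s}=\E_{y\sim\nu_1^\circ}\nnorm{\Delta_yf}_{\nu_2,\ldots,\nu_s}^{2^{s-1}}$.
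\item[(B2)] If the $2^s$ copies of $f$ in the definition are replaced by different functions, the result is bounded by the product of their seminorms. In particular, adding a direction decreases a seminorm by at most a constant factor.
\item[(B3)] Replacing a direction $\nu*\nu'$ by $\nu$ does not decrease the seminorm.
\item[(B4)] If $s\ge2$ and $\nu_1^\circ\le M\nu^\circ$, then $\nnorm f^{2^s}_{\nu_1,\nu_2,\ldots,\nu_s}\le M\nnorm f^{2^s}_{\nu,\nu_2,\ldots,\nu_s}$.
\end{enumerate}
We also use the following consequence of the Cauchy--Schwarz inequality. If $h=(h_1,\ldots,h_r)$ ranges over a product of finite sets, $|b_j|\le 1$, and $b_j$ does not depend on $h_j$, then
\begin{equation}\label{E:boxCS}
\Big|\E_hF(h)\prod_{j=1}^rb_j(h)\Big|^{2^r}\le\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}F(h^\omega),\qquad h^\omega=(h_1^{\omega_1},\ldots,h_r^{\omega_r}).
\end{equation}

For $f\colon\Z^d\to\mathbb C$ supported in $|u|\ll K$ we put $\int f=K^{-d}\sum_uf(u)$ and $\norm f_{U^s}^{2^s}=K^{-ds}\sum_{y\in(\Z^d)^s}\int\Delta_yf$. For $s\ge2$ this is comparable to the box seminorm whose $s$ directions are all uniform on $[K]^d$.

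\begin{lemma}\label{L:linear}
Let $L_1,\ldots,L_n\colon\Z^d\to Y$ be homomorphisms, and let $\nu_j$ be the law of $L_j(k)$ for uniform $k\in[K]^d$. Let $|w|\le1$ be supported in $|v|\ll K$. If
$$
K^{-d}\sum_vw(v)\int f(x)\prod_{j=1}^nf_j(xL_j(v))\gtrapprox1,
$$
then $\nnorm f_{\nu_1,\nu_1,\nu_2,\ldots,\nu_n}\gtrapprox1$.
\end{lemma}
\begin{proof}
Replace $x$ by $xL_1(k_0)L_1(k_1)\cdots L_n(k_n)$ and $v$ by $v-k_1-\cdots-k_n$, and average over $k_0,\ldots,k_n\in[K]^d$. The factor $w$ does not depend on $k_0$, and the factor $f_j$ does not depend on $k_j$. Apply \eqref{E:boxCS} for each $(x,v)$, and then H\"older's inequality.
\end{proof}

The next lemma and its proof are from \cite{Ku23,KKL}.

\begin{lemma}\label{L:concat}
Let $\nu_{1,h},\ldots,\nu_{s,h}$ be directions indexed by $h$ in a finite set, and let $n=O(1)$ be a power of $2$. If $\E_h\nnorm f_{\nu_{1,h},\ldots,\nu_{s,h}}\gtrapprox1$, then the same holds for an average, over $O(1)$ independent copies of $h$, of seminorms with $O(1)$ directions. Each of these directions is $\nu_{j,h^{(1)}}*\cdots*\nu_{j,h^{(n)}}$ for some $j$ and some $n$ distinct copies of $h$.
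\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{E:onestep}
\E_{h,h'}\nnorm f_{\nu_{1,h}*\nu_{1,h'},\ \nu_{2,h},\ldots,\nu_{s,h},\ \nu_{2,h'},\ldots,\nu_{s,h'}}\gtrapprox1 .
\end{equation}
The hypothesis gives $\E_h\E_{y\sim\nu_{1,h}^\circ}\int f(x)\overline{f(xy)}D_{h,y}(x)\gtrapprox1$, where $D_{h,y}$ is an average over cubes in the directions $\nu_{2,h},\ldots,\nu_{s,h}$ with the vertex $x$ left out. By Cauchy--Schwarz,
$$
\E_{h,h',y,y'}\int\overline{f(xy)}f(xy')D_{h,y}(x)\overline{D_{h',y'}(x)}\gtrapprox1.
$$
For $s=1$ this is \eqref{E:onestep}. For $s\ge2$, (B2) bounds the integral by a constant times the seminorm of $\overline{f(\cdot\,y)}f(\cdot\,y')$ in the last $2s-2$ directions of \eqref{E:onestep}, and (B1) gives \eqref{E:onestep}.

Now mark $a$ of the directions. We claim that one can pass to an average in which each direction is either a convolution of two independent copies of a marked direction, or a copy of an unmarked one. For $a=0$ this is trivial. Otherwise apply \eqref{E:onestep} to a marked direction, and regard the new convolution as unmarked. Fix $h'$, absorb the directions that depend only on $h'$ into $f$ by (B1), and apply the claim for $a-1$ in the variable $h$. Then do the same in the variable $h'$. This proves the claim. Taking $a=s$ gives the case $n=2$, and the general case follows by iteration.
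\end{proof}

\subsection{Exponential sums}
We use Weyl's inequality in the following form (see \cite{GT}). Let $P=\sum_\alpha\theta_\alpha u^\alpha$ be a real polynomial of bounded degree in boundedly many variables, and let $V$ be a box in $|u|\ll H$ with sides $\gg H$. If $|\E_{u\in V}e(P(u))|\ge\eta$, then there is a positive integer $q\ll\eta^{-O(1)}$ with
\begin{equation}\label{E:weyl}
\|q\theta_\alpha\|\ll\eta^{-O(1)}H^{-|\alpha|}\quad\text{for all }\alpha\ne0 .
\end{equation}
The next fact follows by smoothing and Fourier expansion.
\begin{enumerate}
\item[(F)] Let $V$ be the intersection of a rectangle with a coset of $q\Z^2$, where $q$ is moderate, and let $\eps\gtrapprox1$. Up to an error of mean modulus at most $\eps$ on $[H]^2$, we have ${\bf 1}_V(v)=\sum_\beta c_\beta e(\beta\cdot v)$ with $\sum|c_\beta|$ moderate.
\end{enumerate}

\subsection{Nilsequences}
We use the notions of filtered nilmanifold, complexity and Lipschitz norm from \cite{Leng,LSS}. By a \emph{nilsequence} on $\Z^d$ we mean a function $u\mapsto F(g(u)\Gamma)$ such that:
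\begin{itemize}
\item $\cN/\Gamma$ is a filtered nilmanifold of degree $O(1)$, dimension at most $(\log\frac1\delta)^{O(1)}$ and moderate complexity;
\item $|F|\le1$, and $F$ has moderate Lipschitz norm;
\item $\log g$ is a polynomial of degree $O(1)$ with values in the Lie algebra of $\cN$.
\end{itemize}
Polynomial sequences in the usual sense satisfy the last condition. Conversely, if $\log g$ has degree at most $k$, then $g$ is polynomial for the filtration $(\cN_{\lceil i/k\rceil})_i$. Nilsequences are closed under complex conjugation, products of $O(1)$ factors, and composition with integer polynomial maps of bounded degree.

\begin{theorem}[{\cite[Theorem 1.2 and Lemma B.5]{LSS}}]\label{T:LSS}
Let $f\colon[K]\to\mathbb C$ be bounded by $1$, and let $s=O(1)$. If $\norm f_{U^{s+1}}\gtrapprox1$, then $\int f\psi\gtrapprox1$ for a nilsequence $\psi$ that is polynomial for a filtration of degree $s$. Conversely, if $\int f\psi\gtrapprox1$ for such a $\psi$, then $\norm f_{U^{s+1}}\gtrapprox1$.
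\end{theorem}

\begin{corollary}\label{C:inverse}
Let $d=O(1)$, and let $f\colon\Z^d\to\mathbb C$ be bounded by $1$ and supported in $|u|\ll K$. Then $\norm f_{U^s}\gtrapprox1$ for some $2\le s=O(1)$ if and only if $\int f\psi\gtrapprox1$ for some nilsequence $\psi$.
\end{corollary}
\begin{proof}
For large $C$, the map $u\mapsto\sum_j(CK)^{j-1}u_j$ is a Freiman isomorphism on the support of $f$. This reduces the forward implication to Theorem~\ref{T:LSS}.

For the converse, let $R$ be moderate. For many pairs $(u,q)$ with $|u|\ll K$ and $q\in[K/R]^d$, the sequence $r\mapsto f(u+rq)$ correlates with a nilsequence on $[R]$. So its $U^k$ norm is $\gtrapprox1$ for some $k=O(1)$. Summing over $u$ and $q$ gives
$$
\E_{|r_1|,\ldots,|r_k|\le R}\Big|\E_q\int\Delta_{(r_1q,\ldots,r_kq)}f\Big|\gtrapprox1,
$$
with a bound independent of $R$. If $R$ is large enough, we can therefore fix $r$ for which the inner average is $\gtrapprox1$ and $\omega\cdot r\ne0$ for all nonzero $\omega\in\{0,1\}^k$. Now apply Lemma~\ref{L:linear} and (B4).
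\end{proof}

Let $\cN$ be at most $j$-step nilpotent, and let $\cN_{(j)}$ be the $j$-th term of its lower central series. We then say that the nilsequence has \emph{step} $j$; step $0$ means constant. It is \emph{vertical} if $F(zx)=e(\xi(z))F(x)$ for $z\in\cN_{(j)}$, with a frequency $\xi$ of moderate size. For any $\eps\gtrapprox1$, a nilsequence of step $j\geq 1$ is uniformly within $\eps$ of a sum of moderately many vertical ones with the same $g$ \cite[Lemma A.6]{Leng}.

\begin{theorem}[{\cite[Theorem 4]{Leng}}]\label{T:Leng}
Suppose that a vertical nilsequence of step $j$ with frequency $\xi\neq0$ satisfies $\E_{v\in[H]^2}F(g(v)\Gamma)\gtrapprox1$. Then there are at most $\dim\cN$ continuous homomorphisms $\eta_a\colon\cN\to\R$ of moderate size, with $\eta_a(\Gamma)\subset\Z$, such that:
\begin{enumerate}
\item $\xi$ vanishes on $\cN'_{(j)}$, where $\cN'=\bigcap_a\ker\eta_a$;
\item for $\alpha\ne0$, the coefficient of $v^\alpha$ in $\eta_a\circ g$ is within $MH^{-|\alpha|}$ of a rational number with denominator $O(1)$, where $M$ is moderate.
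\end{enumerate}
\end{theorem}
We have converted the second conclusion from the binomial basis to the monomial basis. We also use that complexities and Lipschitz norms stay moderate under passing to rational subgroups or quotients of moderate height, and under translation by elements of moderate size \cite[Appendix B]{Leng}.

\section{Seminorm estimates for the highest degree iterate}\label{S:highest}

\subsection{The model group}
In Sections~\ref{S:highest}--\ref{S:corr}, $p_1>\cdots>p_\ell\ge2$ are arbitrary integers. Let $A_i=\Z^{p_i+1}$, and for $v\in\Z^2$ put
$$
\gamma_i(v)=(v_1^{p_i},v_1^{p_i-1}v_2,\ldots,v_2^{p_i})\in A_i .
$$
Let $Z=\bigoplus_{i<j}A_i\otimes A_j$. Let $G$ be the set $(\bigoplus_iA_i)\times Z$ with the product
$$
(a,z)(a',z')=\Big(a+a',\ z+z'+\sum_{i<j}a_i'\otimes a_j\Big).
$$
The $A_i$ are subgroups of $G$, and $Z$ is central. Any homomorphisms from the $A_i$ to a two-step nilpotent group extend to $G$, because commutators in such a group are bilinear. We give $A_i$ the \emph{weight} $p_i$ and $A_i\otimes A_j$ the weight $p_i+p_j$. A subgroup $J\le Z$ is \emph{homogeneous} if it is generated by elements of pure weight and $Z/J$ is torsion free.

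Given $H\in\N$, let $Q$ be the quotient of $G$ in which $A_i\otimes A_j$ is reduced modulo $2H^{p_i+p_j}$. We normalize $\int$ on $Q$ so that the set where $a_i\in[H^{p_i}]^{p_i+1}$ for all $i$ has measure $1$. A function on $Q$ is \emph{admissible} if it is bounded by $1$ and supported where $|a_i|\ll H^{p_i}$ for all $i$. As a direction, $A_i$ stands for the uniform measure on $[H^{p_i}]^{p_i+1}$, and $J\le Z$ stands for the uniform measure on its finite image in $Q$. We write $A_i^{\times s}$ for $s$ copies of $A_i$.

A \emph{nilweight} is a function $W(x,v)$ that is admissible in $x$ and is a nilsequence in $v\in\Z^2$ for every $x$, with uniform constants. For nonempty $I\subset[\ell]$ and admissible $f_i$ we study
\begin{equation}\label{E:Lambda}
\Lambda=\int\E_{v\in[H]^2}\,W(x,v)\prod_{i\in I}f_i(x\gamma_i(v)).
\end{equation}
To simplify the notation we suppose that $\min I=1$, and we put $A=A_1$, $p=p_1$, $\gamma=\gamma_1$. The general case is the same, since the groups $A_i$ with $i\notin I$ never occur in the translations below.

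\begin{proposition}\label{P:PET}
Let $J\le Z$ be homogeneous. If $f_1$ is $J$-invariant and $\Lambda\gtrapprox1$, then
$$
\nnorm{f_1}_{J_1,\ldots,J_r,A^{\times s}}\gtrapprox1
$$
for some $r\ge0$, $s\ge2$ and homogeneous subgroups $J_1,\ldots,J_r$ that strictly contain $J$. If $|I|=1$, one can take $r=0$.
\end{proposition}
Here $r$, $s$ and the $J_j$ depend only on the $p_i$, on $I$ and $J$, and on the degree of $W$. Constants may depend on $J$. Only $O(1)$ subgroups will arise.

\subsection{Families and the van der Corput operation}
A \emph{map} is a function $g(v,h)$ of $v\in\Z^2$ and of auxiliary variables $h_1,\ldots,h_t\in\Z^2$, with values in the group generated by the $A_i$, $i\in I$, whose coordinates of weight $w$ are integer forms of degree $w$. Maps form a group. We usually suppress $h$, and the words ``degree'' and ``constant'' refer to the variable $v$ unless we say otherwise.

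A \emph{family} is a finite list of maps, each with a label in $I$, whose first member is the identity with label $1$. It is \emph{large} if
$$
\E_{v,h}\,w(v,h)\int\prod_gf_g(xg(v,h))\gtrapprox1 .
$$
Here $(v,h)$ ranges over a cube centered at $0$ with side comparable to $H$, $|w|\le1$, and $f_g$ is $f_i$ or $\bar f_i$ when $g$ has label $i$.

The \emph{operation with pivot $g_*$} deletes all members $g$ for which $g_*^{-1}g$ is constant. It then introduces a new variable $h'$ and adds, for each remaining member $g$, the map
$$
g'(v)=g_*(v)\,g_*(v+h')^{-1}g(v+h')
$$
with the same label. If $g_*$ is a non-constant member of a large family, the new family is large. Indeed, after replacing $x$ by $xg_*(v)^{-1}$, the deleted factors do not depend on $v$. Apply the Cauchy--Schwarz inequality in $(x,h)$, call the two copies of the remaining variable $v$ and $v+h'$, and replace $x$ by $xg_*(v)$. When all labels equal $1$, the same holds for maps with values in $G/J$, because $f_1$ is $J$-invariant.

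Suppose that $\Lambda\gtrapprox1$. By Corollary~\ref{C:inverse}, for many $x$ the function $v\mapsto\prod_if_i(x\gamma_i(v))$ on $[H]^2$ has $U^k$ norm $\gtrapprox1$, for some $k=O(1)$. Expanding this norm and replacing $x$ by $x\gamma(v)^{-1}$, we see that the family
$$
\cF_0=\big(\gamma(v)^{-1}\gamma_i(v+\omega\cdot h)\big)_{i\in I,\ \omega\in\{0,1\}^k}
$$
is large. It is obtained from $(\gamma^{-1}\gamma_i)_{i\in I}$ by $k$ operations with pivot $\gamma^{-1}$.

\subsection{Reducing to affine maps}
We define a decreasing chain of groups of maps. For $0\le d\le p-1$, let $\cK_d$ consist of the maps whose $A_i$-component has degree at most $\max(p_i-d,0)$ for each $i\in I$. Thus maps in $\cK_{p-1}$ have an affine $A$-component and constant $A_i$-components for $i\ne1$. For $p\le d\le d^*:=3p-2$, let $\cK_d$ consist of the maps in $\cK_{p-1}$ whose central component has degree at most $3p-1-d$. Let $\cK_{d^*+1}$ consist of the constant maps. We use the same definitions in $G/J$.

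If $u=(a,z)$ and $u'=(a',z')$ satisfy $a'-a\in A$, then
\begin{equation}\label{E:quotients}
u'u^{-1}=(a'-a,\ z'-z),\qquad u^{-1}u'=\Big(a'-a,\ z'-z-\sum_{j>1}(a_1'-a_1)\otimes a_j\Big).
\end{equation}
It follows that $u(v)^{-1}u(v+h')\in\cK_{d+1}$ whenever $u\in\cK_d$ and $d\le d^*$. Taking $u=g_*^{-1}g$, we get
\begin{equation}\label{E:coset}
g\in g_*\cK_d\quad\Longrightarrow\quad g'\in g\cK_{d+1}.
\end{equation}

\begin{lemma}\label{L:reduce}
Starting from $\cF_0$, one can perform two finite rounds of operations, with non-constant members as pivots, as follows. In the first round the pivots have labels different from $1$, and at its end all labels equal $1$. The second round takes place in $G/J$, its pivots lie outside $\cK_{d^*}$, and at its end all members lie in $\cK_{d^*}$.
\end{lemma}
\begin{proof}
We claim that any left coset of $\cK_d$ other than $\cK_d$ can be emptied by finitely many operations with pivots in that coset. For $d=d^*+1$ one operation suffices. For smaller $d$, \eqref{E:coset} shows that when the pivot lies in the coset, the new copy of a member of the coset stays in the same coset of $\cK_{d+1}$, and the new copy of a member outside the coset stays outside. So we can empty the finitely many occupied subcosets one after the other, by downward induction on $d$.

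By \eqref{E:coset} with $d=0$, members with label $i$ always lie in $\gamma^{-1}\gamma_i\cK_1$. In the first round we empty these cosets for $i\ne1$. In the second round, for $d=2,\ldots,d^*$ in turn, we empty all cosets of $\cK_d$ other than $\cK_d$. At that stage all members lie in $\cK_{d-1}$, so no new coset of $\cK_d$ becomes occupied.
\end{proof}

The final family has at least two members, since each operation adds a copy of the first one. Let $g$ be a member other than the first. By \eqref{E:quotients}, $L(v,h)=g(v,h)g(0,h)^{-1}$ is linear in $v$ and takes values in the abelian group $A\times Z/J$. We write
\begin{equation}\label{E:L}
L(v,h)=\sum_\fm\fm(v,h)\,b_\fm,
\end{equation}
where $\fm$ runs over monomials that are linear in $v$. The coefficient $b_\fm$ has pure weight, equal to the total degree $|\fm|$ of $\fm$.

\begin{lemma}\label{L:track}
Either some $b_\fm$ is a nonzero element of $Z/J$, or those $b_\fm$ that lie in $A$ generate a subgroup of finite index in $A$.
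\end{lemma}
\begin{proof}
For a map $g$, let $o_i(g)$ be $p_i$ minus the degree of its $A_i$-component, and put $o_i(g)=\infty$ if this component is constant. For $u=g_*(v)g_*(v+h')^{-1}$ we have $o_i(u)=o_i(g_*)+1$ if this number is less than $p_i$, and $o_i(u)=\infty$ otherwise. Since $g'=g$ when $h'=0$, no cancellation lowers the degree of $g'$, and
\begin{equation}\label{E:order}
o_i(g')=\min(o_i(u),o_i(g)).
\end{equation}

\emph{Step 1. All members and pivots satisfy $o_i\ge o_1$ for every $i\in I$.} This holds for $\gamma^{-1}$ and the maps $\gamma^{-1}\gamma_i$. If it holds for $g_*$, then it holds for $u$. This is clear when $o_1(u)<\infty$. When $o_1(u)=\infty$ and $i\ne1$, we have $o_i(g_*)\ge p-1\ge p_i$, so $o_i(g_*)=\infty$. Now use \eqref{E:order}.

\emph{Step 2. Only the first member is constant.} Before the second round all pivots have $o_1=0$. Since $p\ge2$, all members but the first then have $o_1\le1$. Suppose that a constant $g'$ appears in the second round. Setting $h'=0$ shows that $g$ is the first member, so $g'=u$. Then the $A$-component of $g_*$ is affine. By Step 1 its other $A_i$-components are constant, and by \eqref{E:quotients} its central component is affine. So $g_*\in\cK_{d^*}$, which is excluded.

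Hence $L\ne0$. If its $A$-component vanishes, the first alternative holds. It remains to treat the case $o_1(g)<\infty$. Call the variables introduced before the second round \emph{early}. For an early variable $h_j$, let $\pi_j$ set all the other early variables equal to $0$.

\emph{Step 3. For each early $h_j$ there is $i$ such that, for all members $g$ with label $1$, the map $\pi_jg$ takes values in the group generated by $A$ and $A_i$.} Indeed, $\pi_j$ turns the pivot of the operation that introduces $h_j$ into $\gamma^{-1}$ or some $\gamma^{-1}\gamma_i$. For the other early operations $\pi_jg'=\pi_jg$. In the second round the pivots have label $1$. The claim follows by induction.

\emph{Step 4. If $g$ has label $1$ and $o_1(g)<\infty$, then $o_1(\pi_jg)=o_1(g)$ for some early $h_j$.} A member with label $1$ that is created together with an early variable $h_j$ has $o_1(g)=o_1(\pi_jg)=1$. In the second round, \eqref{E:order} remains true after applying $\pi_j$. So for $g'$ we may use the index $j$ that works for $g_*$ or for $g$, according to which term attains the minimum.

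Choose $j$ as in Step 4. Then the $A$-component of $\pi_jL$ is nonzero. By Step 3, the central component of $\pi_jL$ has weight $p+p_i>p$. Hence the monomials of total degree $p$ in $\pi_jL$ have $b_\fm\in A$. The $A$-component of $\pi_jL$ is an integer combination of values of $\gamma$ at sums of the variables. So the rational span of its values, which is the span of these $b_\fm$, is invariant under the $p$-th symmetric power representation of $SL_2(\Z)$ on $A\otimes\Q$. This representation is irreducible, so the span is $A\otimes\Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:PET}}
The final family is large. By Lemma~\ref{L:linear}, the average over $h$ of a box seminorm of $f_1$ is $\gtrapprox1$, where each direction is the law of $L(k,h)$, $k\in[H]^2$, for some $L$ as in \eqref{E:L}. Apply Lemma~\ref{L:concat} with a large $n=O(1)$.

Consider one of the resulting directions $\nu$, coming from $L$. The measure $\nu^\circ$ is the image under $y\mapsto\sum y_\fm b_\fm$ of a measure $\lambda$ on a box $\mathcal B=\{y:|y_\fm|\ll H^{|\fm|}\}$, obtained by recording the values of the monomials. The Fourier transform of $\lambda$ is nonnegative. Its expectation over the copies of $h$ is $\phi^n$, where
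$$
\phi(\theta)=\E_h\Big|\E_{k\in[H]^2}\,e\Big(\sum_\fm\theta_\fm\fm(k,h)\Big)\Big|^2 .
$$
By \eqref{E:weyl}, the set $\{\phi\ge\eta\}$ has measure $\ll\eta^{-O(1)}\prod_\fm H^{-|\fm|}$. So if $n$ is large enough, then $\E\norm\lambda_\infty\le\int\phi^n\ll|\mathcal B|^{-1}$.

By Markov's inequality we can fix the copies of $h$ so that the seminorm is $\gtrapprox1$ and $|\mathcal B|\norm\lambda_\infty$ is moderate for every direction. By (B4) we may replace each $\nu$ by the image of the uniform measure on its box $\mathcal B$. By (B3) we may then keep only the coordinates $\fm$ provided by Lemma~\ref{L:track}.

In the second alternative of that lemma, (B4) and (B3) let us replace this direction by $A$. In the first alternative, let $J'/J$ be the largest cyclic subgroup of $Z/J$ containing $b_\fm$. Then $J'$ is homogeneous, and the image of $J'/J$ in $Q/J$ has order dividing $2H^{|\fm|}$. So our direction is bounded by a constant times the uniform measure on this image, and we may replace it by $J'$. Finally, add copies of $A$ by (B2). If $|I|=1$, all maps take values in $A$, and the first alternative does not occur. \qed

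\section{Seminorm estimates for the lower degree iterates}\label{S:lower}

A function $\psi$ on $Q$ is \emph{$A_i$-structured} if $a\mapsto\psi(xa)$ is a nilsequence on $A_i$ for every $x$, with uniform constants. Apply Corollary~\ref{C:inverse} on each coset of $A_i$. It shows that an admissible $f$ satisfies $\nnorm f_{A_i^{\times s}}\gtrapprox1$ for some $2\le s=O(1)$ if and only if $\int f\psi\gtrapprox1$ for some $A_i$-structured $\psi$. We then call $f$ \emph{$A_i$-nonuniform}.

\begin{proposition}\label{P:all}
If $\Lambda\gtrapprox1$ in \eqref{E:Lambda}, then $f_i$ is $A_i$-nonuniform for every $i\in I$.
\end{proposition}

This conclusion is used through the following \emph{replacement argument}. Write $\Lambda=\int f_iD_i$, where $D_i$ is admissible. Replacing $f_i$ by $\bar D_i$ turns $\Lambda$ into $\int|D_i|^2\gtrapprox1$. If this implies that $D_i$ is $A_i$-nonuniform, then we can replace $f_i$ by an $A_i$-structured function $\psi$ and keep $\Lambda\gtrapprox1$. Absorbing $\psi(x\gamma_i(v))$ into the nilweight removes $i$ from $I$.

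\begin{proof}
We prove the proposition under the additional assumption that $f_1$ is invariant under a homogeneous subgroup $J$; the case $J=\{0\}$ is the one we want. We use induction on $|I|$, and for fixed $I$ downward induction on the rank of $J$. The case $|I|=1$ is Proposition~\ref{P:PET}, so let $|I|\ge2$.

Define $\Phi_v$ by $\Phi_v(x\gamma(v))=W(x,v)\prod_{i\in I\setminus\{1\}}f_i(x\gamma_i(v))$, and put
$$
D(y)=\E_{z\in J}\,\E_{v\in[H]^2}\,\Phi_v(yz).
$$
Then $D$ is admissible and $J$-invariant, and $\Lambda=\int f_1D$. Proposition~\ref{P:PET}, with $\bar D$ in place of $f_1$, gives
\begin{equation}\label{E:smooth}
\nnorm D_{J_1,\ldots,J_r,A^{\times s}}\gtrapprox1,
\end{equation}
where each $J_j$ has larger rank than $J$. We show that if $r\ge1$, then $J_r$ can be removed from \eqref{E:smooth} at the cost of increasing $s$. Below, $h$ ranges over the image of $J_1\times\cdots\times J_{r-1}$. When $r=1$ there is no such variable, and the uses of \eqref{E:boxCS} are omitted.

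For many $h$, the function $F=\Delta_hD$ satisfies $\nnorm F_{J_r,A^{\times s}}\gtrapprox1$. Each coset of $AJ_r$ in $Q$ is the product of $A$ and the image of $J_r$. Its contribution to $\nnorm F^{2^{s+1}}_{J_r,A^{\times s}}$ is an average over $z,z'\in J_r$ of the numbers $\nnorm{F(\cdot,z)\overline{F(\cdot,z')}}_{A^{\times s}}^{2^s}$. Choosing the best $z'$ on each coset, we find a $J_r$-invariant admissible function whose product with $F$ is $A$-nonuniform. Hence there are $A$-structured functions $\psi_h$ such that the $J_r$-invariant functions
$$
\Psi_h(y)=\E_{z\in J_r}\overline{(\psi_h\Delta_hD)(yz)}
$$
satisfy
$$
\E_h\int\psi_h\Psi_h\,\Delta_hD=\E_h\int|\Psi_h|^2\gtrapprox1 .
$$

In $\Delta_hD(y)$, expand the factor at $yh_1\cdots h_{r-1}$ using the definition of $D$. Every other factor omits some $h_j$. By \eqref{E:boxCS},
$$
\E_{h^0,h^1}\E_{z\in J}\int\E_v\prod_{\omega}\cC^{|\omega|}\Big(\psi_{h^\omega}(y)\,\Psi_{h^\omega}(y)\,\cC^{r-1}\Phi_v\big(yzh_1^{\omega_1}\cdots h_{r-1}^{\omega_{r-1}}\big)\Big)\gtrapprox1 .
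$$
Substitute $y=x\gamma(v)$. Since $z$ and the $h_j$ are central, the integral again has the form \eqref{E:Lambda}. The functions $\psi_{h^\omega}(x\gamma(v))$ go into the nilweight. For $i\ne1$, the function $f_i$ is replaced by a product of its central translates and their conjugates. The function $f_1$ is replaced by $\prod_\omega\cC^{|\omega|}\Psi_{h^\omega}$, which is $J_r$-invariant. By the induction hypothesis for $J_r$, this last product is $A$-nonuniform for many $(h^0,h^1)$.

Fix a suitable $h^1$ and write $h=h^0$. The product equals $\Psi_hb_h$, where $b_h$ is a product of $J_r$-invariant functions, each independent of some $h_j$. For many $h$ there is an $A$-structured $\psi_h'$ with
$$
\E_{z\in J_r}\int\overline{\psi_h\Delta_hD}\ b_h\ \psi_h'(\cdot\,z)=\int\Psi_hb_h\psi'_h\gtrapprox1 .
$$
So $\bar b_h\Delta_hD$ is $A$-nonuniform for many $h$. That is, for some $s'=O(1)$,
$$
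\E_a\int\E_h\,\Delta_h\Delta_aD\cdot\Delta_a\bar b_h\gtrapprox1,
$$
where $a$ is distributed as in the definition of $\nnorm\cdot_{A^{\times s'}}$. A second use of \eqref{E:boxCS} removes $b_h$ and gives $\nnorm D_{J_1,\ldots,J_{r-1},A^{\times s'}}\gtrapprox1$.

After $r$ such steps we find that $D$ is $A$-nonuniform. So $f_1$ can be replaced by an $A$-structured function, which removes $1$ from $I$. By induction on $|I|$, each $f_i$ with $i\ne1$ is $A_i$-nonuniform.

This has been proved for arbitrary admissible $f_i$, $i\neq1$. So we can go back to the original $\Lambda$ and use the replacement argument to remove an index $i\ne1$. By induction on $|I|$ once more, $f_1$ is $A$-nonuniform.
\end{proof}

\section{Correlation estimates}\label{S:corr}

The goal of this section is the following result on averages along forms.

\begin{theorem}\label{T:forms}
Let $x\mapsto U_x$ be a representation of $G$ by Koopman operators on a probability space $(X,\X,\mu)$. Let $|f_1|,\ldots,|f_\ell|\le1$ and $\beta\in\R^2$. If
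$$
\norm{\E_{v\in[H]^2}\,e(\beta\cdot v)\prod_{i=1}^\ell U_{\gamma_i(v)}f_i}_{L^2(\mu)}\gtrapprox1,
$$
then $\norm{\E_{v\in[H]^2}\,e(\beta'\cdot v)\,U_{\gamma_\ell(v)}f_\ell}_{L^2(\mu)}\gtrapprox1$ for some $\beta'\in\R^2$.
\end{theorem}

In this section we put $p=p_\ell$, $A=A_\ell$, $\gamma=\gamma_\ell$ and $K=H^p$. Averages in $v$ are over $[H]^2$.

\subsection{Correlation estimates for sequences}
A nilsequence $F(g(v)\Gamma)$ on $\Z^2$ is \emph{flat} if all monomials of $\log g$ have degree greater than $p$. Products and conjugates of flat nilsequences are flat.

If $\psi(a)=F(g(a)\Gamma)$ is a nilsequence on $A_i$ and $i<\ell$, then $\psi\circ\gamma_i$ is flat. To see this, write $g(0)=g_0g_1$ with $g_0$ bounded and $g_1\in\Gamma$. Replace $g$ by $g_0^{-1}gg_1^{-1}$ and $F$ by $F(g_0\,\cdot)$. Then $\log g$ has no constant term, and $\gamma_i$ is homogeneous of degree $p_i>p$.

Divide $(0,H]^2$ into $q^2$ equal squares. A \emph{$q$-cell} is the intersection of one of them with a coset of $q\Z^2$.

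\begin{lemma}\label{L:step}
Let $W$ be a flat vertical nilsequence of step $j\ge1$. Suppose that for some $\beta\in\R^2$ and $\theta\in\R^{p+1}$,
\begin{equation}\label{E:resonant}
\E_vW(v)\,e(\beta\cdot v+\theta\cdot\gamma(v))\gtrapprox1 .
\end{equation}
Then for every $\eps\gtrapprox1$ there is a moderate $q$ such that, on each $q$-cell, $W$ is uniformly within $\eps$ of a flat nilsequence of step $j-1$.
\end{lemma}
\begin{proof}
Write $W(v)=F(g(v)\Gamma)$, with frequency $\xi$. If $\xi=0$, pass to the quotient by $\cN_{(j)}$. If $j=1$, then $W$ is a constant times $e(P(v))$, where all monomials of $P$ have degree greater than $p$. By \eqref{E:weyl}, $W$ is almost constant on $q$-cells for a suitable moderate $q$.

Now let $j\ge2$ and $\xi\ne0$. Apply Theorem~\ref{T:Leng} to the sequence $(g(v),\beta\cdot v+\theta\cdot\gamma(v))$ in $\cN\times\R$. Restrict the resulting homomorphisms to $\cN$, and let $\eta_1,\ldots,\eta_r$ be a maximal linearly independent set of restrictions. Then $\cN'=\bigcap_a\ker\eta_a$ is normal in $\cN$, and $\xi$ vanishes on $\cN'_{(j)}$. The second coordinate of our sequence has degree at most $p$, so it does not affect the monomials of $\eta_a\circ g$. Therefore $\eta_a\circ g=\sigma_a+\kappa_a$, where both summands contain only monomials of degree greater than $p$, the coefficients of $\kappa_a$ are rational with denominator $O(1)$, and the coefficient of $v^\alpha$ in $\sigma_a$ is at most a moderate multiple of $H^{-|\alpha|}$.

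Choose rational elements $X_a$ of the Lie algebra, of moderate height, that are dual to the $\eta_a$. Put
$$
\sigma=\exp\Big(\sum_a\sigma_aX_a\Big),\qquad\kappa=\exp\Big(\sum_a\kappa_aX_a\Big),\qquad g'=\sigma^{-1}g\kappa^{-1}.
$$
Then $g'$ takes values in $\cN'$. By the Baker--Campbell--Hausdorff formula, all monomials of $\log g'$ have degree greater than $p$.

For a suitable moderate $q$, on each $q$-cell we have $\kappa(v)\Gamma=\kappa_0\Gamma$ with a fixed bounded $\kappa_0$, and $\sigma(v)$ is as close as we need to a fixed $\sigma_0$ of moderate size. So on this cell $W(v)$ is within $\eps$ of
$$
F'(\kappa_0^{-1}g'(v)\kappa_0\Gamma),\qquad F'=F(\sigma_0\kappa_0\,\cdot).
$$
The sequence $\kappa_0^{-1}g'\kappa_0$ lies in $\cN'$, and its logarithm has the same monomials as $\log g'$. The function $F'$ is invariant under $\cN'_{(j)}$. Passing to $\cN'/\cN'_{(j)}$ completes the proof.
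\end{proof}

Call $\theta\in\R^{p+1}$ \emph{major} if $\|q\theta\|\le M/K$ for some moderate $q\in\N$ and moderate $M$.

\begin{corollary}\label{C:major}
If a flat nilsequence $W$ satisfies \eqref{E:resonant}, then $\theta$ is major.
\end{corollary}
\begin{proof}
We use induction on the step. For step $0$ use \eqref{E:weyl} and $p\ge2$. Otherwise we may assume that $W$ is vertical. Apply Lemma~\ref{L:step}, select one cell, and expand its indicator function by (F). This gives \eqref{E:resonant} with a smaller step, a new $\beta$ and the same $\theta$.
\end{proof}

\begin{lemma}\label{L:lowering}
Let $W_y$, $y\in A$, be flat nilsequences that vanish unless $|y|\ll K$. Put
$$
D(y)=\E_v\,e(\beta\cdot v)\,W_{y-\gamma(v)}(v).
$$
If $\int|D|^2\gtrapprox1$, then some $W_y$ satisfies \eqref{E:resonant} with this $\beta$ and some $\theta$.
\end{lemma}
\begin{proof}
Proposition~\ref{P:PET}, for the group $A$ alone and the function $\bar D$, gives $\norm D_{U^s}\gtrapprox1$ for some $s=O(1)$. We show that if $s\ge3$, then $\norm D_{U^{s-1}}\gtrapprox1$.

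Let $h=(h_1,\ldots,h_{s-2})$ range over a cube in $A^{s-2}$ with side a large multiple of $K$. By (B1) and the inverse theorem for $U^2$, there is a set $\mathcal E$ containing many $h$, and there are frequencies $\theta_h$, such that
\begin{equation}\label{E:fourier}
\int\Delta_hD(y)\,e(\theta_h\cdot y)\gtrapprox1\quad\text{for }h\in\mathcal E .
\end{equation}
Multiply by unimodular constants to make these integrals positive, and sum over $\mathcal E$. Expand the factor $D(y+h_1+\cdots+h_{s-2})$, apply \eqref{E:boxCS}, and replace $y$ by $y+\gamma(v)$. We obtain many pairs $(h^0,h^1)$, with all $h^\omega\in\mathcal E$, for which a product of $2^{s-2}$ of the $W_y$ and their conjugates correlates with $e(\theta'\cdot\gamma(v))$, where
$$
\theta'=\sum_\omega(-1)^{|\omega|}\theta_{h^\omega}.
$$
By Corollary~\ref{C:major}, $\theta'$ is major.

Fix a suitable $h^1$. For any $\eps\gtrapprox1$, the major frequencies are covered modulo $1$ by moderately many cubes of side $\eps/K$. So for many $h\in\mathcal E$ we have $\theta_h=\sum_j\vartheta_j(h)+O(\eps/K)$ modulo $1$, where $\vartheta_j$ does not depend on $h_j$. If $\eps$ is small compared with the bound in \eqref{E:fourier}, it follows that
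$$
\E_h\Big|\int\Delta_hD(y)\,e\Big(\sum_j\vartheta_j(h)\cdot y\Big)\Big|^2\gtrapprox1 .
$$
Expand the square, and use \eqref{E:boxCS} to remove the phases. This gives $\norm D_{U^{s-1}}\gtrapprox1$.

Thus $\norm D_{U^2}\gtrapprox1$, and $\int D(y)e(\theta\cdot y)\gtrapprox1$ for some $\theta$. Expanding $D$ and replacing $y$ by $y+\gamma(v)$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{T:forms}}
For $\zeta\in X$ put
$$
M_{j,\beta}(\zeta)=\sup_W\big|\E_v\,e(\beta\cdot v)\,W(v)\,(U_{\gamma(v)}f_\ell)(\zeta)\big|,
$$
where $W$ runs over the flat nilsequences of step $j$ with given implicit constants. These constants may grow at each stage of the argument. All such suprema are measurable, being continuous functions of the finitely many numbers $U_{\gamma(v)}f_\ell(\zeta)$.

We first show that $\int M_{j,\beta}\,d\mu\gtrapprox1$ for some $j=O(1)$. For $t=1,2$, let $B_t\subset G$ be the set where every coordinate of weight $w$ lies in $[tH^w]$. Then $B_1\gamma_i(v)\subset B_2$ for $v\in[H]^2$, and $B_2$ injects into $Q$. For each $\zeta$ we may therefore regard $F_i(x)={\bf 1}_{B_2}(x)\,U_xf_i(\zeta)$ as an admissible function on $Q$. Since $\mu$ is invariant, for many $\zeta$ we have
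$$
\E_{x\in B_1}\Big|\E_v\,e(\beta\cdot v)\prod_{i=1}^\ell F_i(x\gamma_i(v))\Big|\gtrapprox1 .
$$
Up to a constant factor this is \eqref{E:Lambda}, with a nilweight $\varphi(x)e(\beta\cdot v)$ supported on $B_1$. By Proposition~\ref{P:all} and the replacement argument, we can replace $F_1,\ldots,F_{\ell-1}$ by structured functions. For each $x$, the product of the corresponding factors is a flat nilsequence in $v$. Hence $\E_{x\in B_1}U_xM_{j,\beta}(\zeta)\gtrapprox1$ for many $\zeta$, which proves our claim.

It remains to show that if $j\ge1$ and $\int M_{j,\beta}\,d\mu\gtrapprox1$, then $\int M_{j-1,\beta'}\,d\mu\gtrapprox1$ for some $\beta'$. Indeed, the case $j=0$ is the conclusion of the theorem. We may restrict the supremum to vertical $W$; let $\rho\gtrapprox1$ be its integral. Call $W$ \emph{resonant} if the average in \eqref{E:resonant} has modulus at least $\eta$ for some $\theta$. Let $M'$ be the supremum over the non-resonant $W$.

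Suppose that $\int M'\,d\mu\ge\rho/2$. Then $\E_{y\in[K]^{p+1}}U_yM'(\zeta)\ge\rho/2$ for some $\zeta$. For each such $y$ choose a non-resonant $W_y$ that nearly attains the supremum, multiplied by a suitable unimodular constant. Put $W_y=0$ for the other $y\in A$. The function $D$ of Lemma~\ref{L:lowering} then correlates with $y\mapsto U_yf_\ell(\zeta)$, so $\int|D|^2\gg\rho^2$. That lemma gives \eqref{E:resonant} for some $W_y$, with a bound independent of $\eta$. This is a contradiction if $\eta\gtrapprox1$ is small enough.

So for many $\zeta$, the average in the definition of $M_{j,\beta}(\zeta)$ is $\gtrapprox1$ for a resonant $W$. By Lemma~\ref{L:step}, it remains $\gtrapprox1$ when $W$ is replaced by ${\bf 1}_VW'$, where $V$ is a $q$-cell with moderate $q$, and $W'$ is flat of step $j-1$. There are moderately many such cells, so we may take $V$ independent of $\zeta$. Expanding ${\bf 1}_V$ by (F) gives $\int M_{j-1,\beta'}\,d\mu\gtrapprox1$ for some $\beta'$. \qed

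\section{From rational powers to binary forms}\label{S:forms}

We return to the exponents $c_i=p_i/m\notin\Z$.

\begin{proposition}\label{P:forms}
Let $\eps>0$ be small, let $H\ge\eps^{-2}$ be an integer, and let $B$ exceed a sufficiently large constant power of $H$. Put
$$
V=\{v\in[H]^2:v_1\ge(1-\eps^2)H\}.
$$
There are random integer binary forms $\fn,P_1,\ldots,P_\ell$, of degrees $m,p_1,\ldots,p_\ell$, such that:
\begin{enumerate}
\item $[\fn(v)^{c_i}]=P_i(v)$ for all $v\in V$ and all $i$.
\item For each primitive $v\in V$, the law of $\fn(v)$ is within $O(\eps)$, in total variation, of the uniform law on the integers in $(B^m,(1+\eps)^mB^m]$.
\item If $\lambda_i$ is the coefficient of $v_1^{p_i-1}v_2$ in $P_i$ and $\theta\in\R$, then $|\E\,e(\theta\lambda_i)|\ll1/H$ unless $\|\theta\|\le H^{O(1)}B^{-p_i}$.
\end{enumerate}
\end{proposition}

\subsection{An equidistribution lemma}
Let $b$ be uniform in $[B/H,(1+\eps)B/H]\times[0,B/H^2]$, and put $\tau(v)=b\cdot v$. Let $E=B^{1/(2\lceil c_1\rceil)}$. Let $z$ be a binary form of degree $m$ whose coefficients are uniform in $[E]$, and independent of each other and of $b$. Define
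$$
\fn=[\tau^m]+z,\qquad\rho=\fn-\tau^m,\qquad R_i=\sum_{0\le j<c_i}\binom{c_i}j\tau^{p_i-jm}\rho^j,
$$
where the integer part of a form is taken coefficient by coefficient. Then $R_i$ is a real form of degree $p_i$. For $1\le v_1\le H$ and $0\le v_2\le H$ we have $\tau(v)\ge B/H$ and $|\rho(v)|\ll EH^m$. So Taylor's theorem gives
\begin{equation}\label{E:taylor}
\fn(v)^{c_i}=R_i(v)+O(H^{O(1)}B^{-1/2}).
\end{equation}

Let $v$ be such a vector and suppose that it is primitive. Complete it to a basis $v,v'$ of $\Z^2$ with entries of size at most $H$, and write
$$
\tau(v+hv')=t_0+t_1h,\qquad\rho(v+hv')=\sum_{a=0}^m\rho_ah^a,\qquad R_i(v+hv')=\sum_{r=0}^{p_i}R_{ir}h^r .
$$
This change of coordinates preserves the lattice of integer forms, and it changes sizes by factors $H^{O(1)}$. The point $t=(t_0,t_1)$ is uniform on a parallelogram of area at least $B^2H^{-4}$ inside a square $\mathcal S=\{|t|\ll B\}$.

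The integer $\fn(v)-[t_0^m]-z(v)$ depends only on $b$ and has size $H^{O(1)}$. We can cancel it by translating $z$ by an integer form of size $H^{O(1)}$. Hence:
\begin{enumerate}
\item[(T)] In the average of a bounded function of $(b,\fn(v),z)$ that has Lipschitz constant $H^{O(1)}/E$ in $z$, replacing $\fn(v)$ by $[t_0^m]+z(v)$ causes an error of at most $H^{O(1)}/E$.
\end{enumerate}

\begin{lemma}\label{L:equi}
Let $C\ge1$, and let $B$ exceed a power of $H$ that is large in terms of $C$. Let $|\phi|\le1$, and let $k_{ir}$, $1\le r\le p_i$, be real numbers. If
$$
\Big|\E\,\phi(\fn(v))\,e\Big(\sum_i\sum_{r\ge1}k_{ir}R_{ir}\Big)\Big|\ge H^{-C},
$$
then $|k_{ir}|\le H^{O_C(1)}B^{-p_i}$ for all $i$ and all $r\geq 1$.
\end{lemma}
\begin{proof}
Constants may depend on $C$. We use van der Corput's estimate: if a real polynomial $P$ of bounded degree has oscillation $\omega$ on an interval or a square, then the mean of $e(P)$ there is $O(\omega^{-c})$ for some $0<c<1$. By means of the Fej\'er kernel, it implies that
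\begin{equation}\label{E:sublevel}
\text{the set where $\|P\|\le\sigma$ has relative measure }\ll\sigma+(\sigma/\omega)^c .
\end{equation}

The phase in the lemma is a polynomial $\Theta(t,\rho)=\sum_\alpha\Theta_\alpha(t)\rho^\alpha$ in $t$ and $\rho_0,\ldots,\rho_m$. No $\Theta_\alpha$ has a constant term, because $p_i-jm\ge1$ for $j<c_i$. Call $\alpha$ \emph{relevant} if $\alpha_a>0$ for some $a\ge1$. We claim that
\begin{equation}\label{E:Theta}
\sup_{\mathcal S}|\Theta_\alpha|\le H^{O(1)}E^{-|\alpha|}\quad\text{for relevant }\alpha .
\end{equation}

Let $E'=EH^{-C_1}$ with $C_1$ a large constant. By translating $z$ we may add to $(\rho_0,\ldots,\rho_m)$ an arbitrary vector $(y_0,y)\in[E']\times[E']^m$, with negligible error. The value $\fn(v)$ does not depend on $y$. So by Cauchy--Schwarz,
$$
\E_{y_0,y,y'}\,e\big(\Theta(t,\rho+(y_0,y))-\Theta(t,\rho+(y_0,y'))\big)\ge H^{-O(1)}
$$
with probability at least $H^{-O(1)}$. For relevant $\alpha$, the coefficient of $(y_0,y)^\alpha$ in this phase is $\sum_{\alpha'\ge\alpha}\binom{\alpha'}\alpha\Theta_{\alpha'}(t)\rho^{\alpha'-\alpha}$.

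Assume that \eqref{E:Theta} holds for all $\alpha'>\alpha$. We have $|\rho_a|\le EH^{O(1)}$. So \eqref{E:weyl} gives a positive integer $q\le H^{O(1)}$ such that $\|q\Theta_\alpha\|\le H^{O(1)}E^{-|\alpha|}$ on a subset of $\mathcal S$ of relative measure at least $H^{-O(1)}$. Since $E$ exceeds a large power of $H$, \eqref{E:sublevel} shows that the oscillation of $\Theta_\alpha$ is at most $H^{O(1)}E^{-|\alpha|}$. As $\Theta_\alpha(0)=0$, this proves \eqref{E:Theta} by downward induction.

For $1\le a\le m$, the coefficient of $\rho_a$ in $\Theta$ is
$$
\sum_{i:\,c_i>1}c_i\sum_{r}k_{ir}\binom{p_i-m}{r-a}t_0^{\,p_i-m-r+a}\,t_1^{\,r-a}.
$$
Its monomials are distinct, and every $k_{ir}$ with $c_i>1$ occurs for some $a$. So \eqref{E:Theta} gives $|k_{ir}|\le H^{O(1)}E^{-1}B^{m-p_i}$ when $c_i>1$. Hence, for $t\in\mathcal S$ and $|\rho_a|\le EH^{O(1)}$, we have $|\Theta-\Theta_0|\le H^{O(1)}$, and $\Theta$ has Lipschitz constant $H^{O(1)}/E$ in $\rho$.

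The coefficients of $\rho-z$ are bounded. So we may replace $\rho$ by $z$ in the phase, and then $\phi(\fn(v))$ by $\phi([t_0^m]+z(v))$, using (T). Fix a suitable $z$. For a set of $t_0$ of measure at least $BH^{-O(1)}$, the integral of $e(\Theta)$ over an interval in $t_1$ has modulus at least $BH^{-O(1)}$. By van der Corput's estimate, $\Theta$ has oscillation at most $H^{O(1)}$ on that interval, and so does $\Theta_0$.

A polynomial of bounded degree is controlled, up to a factor $H^{O(1)}$, by its values on a set of relative measure $H^{-O(1)}$. Therefore
$$
\Theta_0(t_0,t_1)-\Theta_0(t_0,0)=\sum_i\sum_{r\ge1}k_{ir}\binom{p_i}rt_0^{\,p_i-r}t_1^{\,r}
$$
is bounded by $H^{O(1)}$ on $\mathcal S$. The monomials are again distinct, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:forms}}
Let $R$ be the vector of all coefficients of $R_1,\ldots,R_\ell$ in the original coordinates, taken modulo $1$. On the corresponding torus let $\chi$ be a product of smooth probability densities, chosen as follows. For the coefficient of $v_1^{p_i}$ in $R_i$, the density is supported in $H^{-p_i}[\eps,1-\eps]$ and bounded by $(1+O(\eps))H^{p_i}$. For the other coefficients of $R_i$ it is supported in $[0,H^{-p_i-1}]$. We can arrange that the Fourier coefficients of $\chi$ at frequencies larger than some $H^{O(1)}$ have absolute sum $O(1/H)$.

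In the coordinates attached to a primitive $v$, a character of $R$ has the form $e(\sum_i\sum_{r\ge0}k_{ir}R_{ir})$ with integers $k_{ir}$. For frequencies of size $H^{O(1)}$, \eqref{E:taylor} shows that the terms with $r=0$ give a function of $\fn(v)$, up to a negligible error. So by Lemma~\ref{L:equi}, the correlation of such a character with any $\phi(\fn(v))$ is smaller than any prescribed power of $1/H$, unless $k_{ir}=0$ for all $r\ge1$. The exceptional characters are those that factor through evaluation at $v$. No nontrivial character factors through evaluation at both $(1,0)$ and $(1,1)$. Hence
\begin{equation}\label{E:mass}
\E\,\chi(R)=1+O(1/H).
\end{equation}
We weight our probability measure by $\chi(R)/\E\,\chi(R)$, and we put $P_i=[R_i]$.

If $\chi(R)\ne0$ and $v\in V$, then $R_i(v)-P_i(v)\in[\eps/2,1-\eps/2]$. Together with \eqref{E:taylor} this proves (1).

Let $v\in V$ be primitive, and let $\chi_v$ be the density on $(\R/\Z)^\ell$ of the image of $\chi$ under evaluation at $v$. For the unweighted measure and $|\phi|\le1$, the discussion above gives
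$$
\E\,\chi(R)\phi(\fn(v))=\E\,\chi_v(R_1(v),\ldots,R_\ell(v))\,\phi(\fn(v))+O(1/H).
$$
The terms $v_1^{p_i}$ alone produce a density bounded by $1+O(\eps)$, and convolution does not increase this bound. So $\chi_v\le1+O(\eps)$. Taking $\phi=1$ and using \eqref{E:mass}, we deduce that $\E|\chi_v(R_1(v),\ldots,R_\ell(v))-1|=O(\eps)$. Thus the weighting changes the law of $\fn(v)$ by $O(\eps)$.

By (T), the unweighted law of $\fn(v)$ is very close to that of $[t_0^m]+z(v)$. Here $t_0=b\cdot v$ is within $O(\eps)$ of being uniform on $[B,(1+\eps)B]$, and $z(v)$ is independent of $t_0$ and of size $O(EH^m)$. This proves (2).

For (3), we may assume that $|\theta|\le1/2$. Take $v=(1,0)$ and $v'=(0,1)$. When $\chi(R)\neq0$ we have $e(\theta\lambda_i)=e(\theta R_{i1})+O(1/H)$. In each term of the Fourier expansion of $\chi(R)e(\theta R_{i1})$, the coefficient of $R_{i1}$ has modulus at least $\|\theta\|$. Now apply Lemma~\ref{L:equi}. \qed

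\section{Proof of convergence}\label{S:proof}

\subsection{The spectrum of the slowest iterate}
Fix a two-step system. For $0\le j\le\ell$, an interval $I\subset[N]$, and real numbers $\theta_{j+1},\ldots,\theta_\ell$, put
$$
\mathcal A_j=\frac1N\sum_{n\in I}e\Big(\sum_{i>j}\theta_i[n^{c_i}]\Big)\prod_{i\le j}T_i^{[n^{c_i}]}f_i .
$$
When $j$ is given, $\sigma_f$ denotes the spectral measure of $f$ for $T_j$, so that $\langle T_j^kf,f\rangle=\int e(k\theta)\,d\sigma_f(\theta)$.

\begin{proposition}\label{P:spectrum}
Let $j\ge1$ and $|f_1|,\ldots,|f_j|\le1$. Let $\theta_{j+1},\ldots,\theta_\ell$ be rationals with moderate denominators. If $\norm{\mathcal A_j}_2\gtrapprox1$, then there are a rational $\theta_j$ with moderate denominator and a moderate $M$ such that
$$
\sigma_{f_j}\{\theta:\|\theta-\theta_j\|\le MN^{-c_j}\}\gtrapprox1 .
$$
\end{proposition}
\begin{proof}
Let $\eta\gtrapprox1$ be a lower bound for $\norm{\mathcal A_j}_2$, and let $\eps$ be a small constant multiple of $\eta$. Apart from $O(\eps N)$ integers, $I$ is a disjoint union of intervals $(B^m,(1+\eps)^mB^m]$ with $B^m\ge\eps N$. On one of them the normalized average has norm at least $\eta/2$.

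Apply Proposition~\ref{P:forms} with a moderate $H$ that we choose at the end. Until then, no bound depends on $H$ unless this is displayed. Let $V^*$ be the set of primitive vectors in $V$, so that $|V^*|\gg\eps^2H^2$. By (1) and (2), with probability $\gg\eta$ we have
$$
\norm{\E_{v\in V^*}\,e\Big(\sum_{i>j}\theta_iP_i(v)\Big)\prod_{i\le j}T_i^{P_i(v)}f_i}_2\gg\eta .
$$
The phase here is periodic with moderate period. The condition that $v$ be primitive can be expressed by M\"obius inversion, and the divisors larger than $d$ contribute $O(1/d)$ on average. So by (F), for some $\beta$,
$$
\norm{\E_{v\in[H]^2}\,e(\beta\cdot v)\prod_{i\le j}T_i^{P_i(v)}f_i}_2\gtrapprox1 .
$$

For $a\in A_i$ let $U_a$ be the power of $T_i$ whose exponent is the scalar product of $a$ with the coefficient vector of $P_i$. Then $U_{\gamma_i(v)}=T_i^{P_i(v)}$. Since the system is two-step, these operators extend to a representation of the group $G$ formed with $p_1,\ldots,p_j$. Theorem~\ref{T:forms} gives
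$$
\int\big|\E_{v\in[H]^2}\,e(\beta'\cdot v+\theta P_j(v))\big|^2\,d\sigma_{f_j}(\theta)\gtrapprox1
$$
for some $\beta'$. We apply \eqref{E:weyl}, use $p_j\ge2$, and average over the random forms. This gives a moderate $q$ such that
\begin{equation}\label{E:prob}
\int\mathbb P\big(\|q\theta\lambda_j\|\le1/H\big)\,d\sigma_{f_j}(\theta)\gtrapprox1 .
\end{equation}
By (3) and the Fej\'er kernel, the probability is $O(1/H)$ unless $\|kq\theta\|\le H^{O(1)}B^{-p_j}$ for some $k\in[H]$. Now choose $H$ moderate, but large enough for the preceding steps and large compared with the reciprocal of the bound in \eqref{E:prob}. Then the exceptional $\theta$ have $\sigma_{f_j}$-measure $\gtrapprox1$. They lie in moderately many arcs of the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{T:decay}}
Suppose that the norm in the theorem is at least $\delta$. It suffices to reach a contradiction when $N$ exceeds a suitable moderate quantity.

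For $j=\ell,\ldots,0$ we find an interval $I$ and rationals $\theta_{j+1},\ldots,\theta_\ell$ with moderate denominators such that $\norm{\mathcal A_j}_2\gtrapprox1$, and such that $\theta_k\notin\Z$ if $k>j$. The case $j=\ell$ is our assumption. Suppose that this has been done for some $j\ge1$. Put $f_0=\mathcal A_j$, and define $D$ by requiring that $\langle f,D\rangle$ be the inner product with $f_0$ of the average $\mathcal A_j$ formed with $f$ in place of $f_j$. Then $|D|\le1$ and $\langle f_j,D\rangle\gtrapprox1$.

If $j\ne k$, apply Proposition~\ref{P:spectrum} with $D$ in place of $f_j$. If $j=k$, then $\norm{D-T_j^{-1}D}_2\gtrapprox1$, and we apply it with $\frac14(1-T_j)(1-T_j^{-1})D$ in place of $f_j$. This function has spectral measure $\frac1{16}|1-e(\theta)|^4\sigma_D$, which gives negligible mass to the arc around $0$. In both cases we obtain $\theta_j$ and $M$ with
$$
\sigma_D\{\theta:\|\theta-\theta_j\|\le MN^{-c_j}\}\gtrapprox1,
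$$
and $\theta_j\notin\Z$ if $j=k$.

Let $K$ be the integer part of $N^{c_j}/(10M)$. Put $S=\E_{u\in[K]}e(-u\theta_j)T_j^u$ and $f=S^*SD$. Then $|f|\le1$ and $\langle f,D\rangle=\norm{SD}_2^2\gtrapprox1$. So we may replace $f_j$ by $f$. Moreover,
$$
\norm{T_j^uf-e(u\theta_j)f}_\infty\le2|u|/K\quad\text{for all }u\in\Z .
$$
For a small $\eps\gtrapprox1$, divide $I$ into moderately many intervals on which $[n^{c_j}]$ varies by at most $\eps K$. On each of them, $T_j^{[n^{c_j}]}f$ is uniformly within $2\eps$ of $e(\theta_j[n^{c_j}])$ times a fixed function bounded by $1$. So one of these intervals gives $\norm{\mathcal A_{j-1}}_2\gtrapprox1$.

For $j=0$ we obtain
\begin{equation}\label{E:last}
\frac1N\sum_{n\in I}e\Big(\sum_{i=1}^\ell\theta_i[n^{c_i}]\Big)\gtrapprox1,\qquad\theta_k\notin\Z .
\end{equation}
Let $q$ be a common denominator of the $\theta_i$. The residue of $[n^{c_i}]$ modulo $q$ is determined by the interval of length $1/q$ that contains $n^{c_i}/q$ modulo $1$. The $c_i$ are distinct non-integers. So van der Corput's derivative test \cite{GK} and the Erd\H os--Tur\'an--Koksma inequality \cite{KN} show that each vector of residues occurs for $|I|q^{-\ell}+O(q^{O(1)}N^{1-c})$ values of $n\in I$, where $c>0$ is a constant. The left side of \eqref{E:last} is therefore $O(q^{O(1)}N^{-c})$. This is the desired contradiction. \qed

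\subsection{Proof of Theorem~\ref{T:main}}
Suppose first that one of the functions is $g-T_kg$ with $g$ bounded. For every $\lambda>1$, Theorem~\ref{T:decay} shows that the $L^2$ norms of the averages of length $[\lambda^r]$, $r\in\N$, are summable. So these averages tend to $0$ almost everywhere. Since the summands are bounded, letting $\lambda\to1$ along a sequence shows that the full sequence of averages tends to $0$ almost everywhere.

In general we may assume that $|f_i|\le1$. Let $\tilde f_i=\E(f_i|\cI_{T_i})$, and put $e_i=\E_{u\in[K]}T_i^uf_i-\tilde f_i$. Then $f_i-e_i=\tilde f_i+g_i-T_ig_i$ with $g_i$ bounded. By multilinearity and the previous paragraph, the averages formed with the functions $f_i-e_i$ converge almost everywhere to $\tilde f_1\cdots\tilde f_\ell$. They differ from the original averages by at most
$$
3^\ell\sum_{i=1}^\ell\frac1N\sum_{n=1}^NT_i^{[n^{c_i}]}|e_i| .
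$$
Averages of one bounded function along $[n^c]$ converge almost everywhere for every positive non-integer $c$ \cite{BKQW}. So the last expression converges almost everywhere to a function with integral $3^\ell\sum_i\norm{e_i}_1$. By the mean ergodic theorem, this integral tends to $0$ as $K\to\infty$. The theorem follows. \qed

\end{document}
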